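\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ce}{\coloneqq}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

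\title{A removal lemma without towers and the\\ Ruzsa--Szemer\'edi problem for larger cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $r>j\ge r/2+1$. We prove that if an $n$-vertex graph has at most $\delta n^r$ copies of $K_r$, then it has a family of at most $\eps n^j$ copies of $K_j$ such that every $K_r$ contains one of them, where $1/\delta=\exp\bigl(\eps^{-O(\log(1/\eps))}\bigr)$. The previous bound, which comes from the graph removal lemma, is a tower of height $O(\log(1/\eps))$. It follows that a graph in which every $K_j$ lies in at most one $K_r$ has at most $n^j\exp(-\Omega(\sqrt{\log\log n}))$ copies of $K_r$. In particular, this applies to $\ex(n,K_r,K_{1,\ldots,1,2})$ for every $r\ge4$; the case $r=3$, which we do not cover, is the Ruzsa--Szemer\'edi problem. The main tool is the noncommutative Khintchine inequality.
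\end{abstract}

\section{Introduction}\label{sec:intro}

Given graphs $F$ and $H$, let $\ex(n,F,H)$ be the largest number of copies of $F$ in an $H$-free graph on $n$ vertices. This is the \emph{generalized Tur\'an number} of Alon and Shikhelman~\cite{AS}. Suppose that $F=K_r$ and that $H=K_{s_1,\ldots,s_r}$ is the complete $r$-partite graph with part sizes $s_1\le\dots\le s_r$. A theorem of Erd\H{o}s~\cite{Erdos}, applied to the hypergraph of $r$-cliques, gives
\begin{equation}\label{eq:erdos}
\ex(n,K_r,K_{s_1,\ldots,s_r})=O\bigl(n^{r-1/(s_1\cdots s_{r-1})}\bigr).
\end{equation}
For $r\ge3$, Balogh, Jiang and Luo~\cite{BJL} and Basu, R\"odl and Zhao~\cite{BRZ} replaced $O$ by $o$ in~\eqref{eq:erdos}, extending a result of Mubayi and Mukherjee~\cite{MM}. These proofs use removal lemmas. Even with the bound of Fox~\cite{Fox}, they save only a factor $\exp(\Omega(\log^*n))$, where $\log^*$ is the iterated logarithm. Calbet and Goenka~\cite{CG} avoided the removal lemma and saved a power of $\log n$ when $r=3$ and $1=s_1<s_2$.

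The case $s_1=\dots=s_{r-1}=1$ is of a different nature. Here the exponent in~\eqref{eq:erdos} is known to be correct, so the whole problem is to find the size of the saving. A graph is $K_{1,\ldots,1,2}$-free (with $r$ parts) exactly when each $K_{r-1}$ lies in at most one $K_r$, and for $r=3$ this is the problem of Ruzsa and Szemer\'edi~\cite{RS}. More generally, for $2\le j<r$, let $f_{j,r}(n)$ be the largest number of copies of $K_r$ in an $n$-vertex graph in which each $K_j$ lies in at most one $K_r$. Then
\begin{equation}\label{eq:known}
n^j\exp\bigl(-O(\sqrt{\log n})\bigr)\le f_{j,r}(n)\le n^j\exp\bigl(-\Omega(\log^*n)\bigr).
\end{equation}
The lower bound is due to Gowers and Janzer~\cite{GJ}; for $(j,r)=(2,3)$ it comes from Behrend's construction~\cite{Behrend}. The upper bound follows from~\cite{Fox}, and as far as we know nothing better was available for any pair $(j,r)$.

In these applications, and in~\cite{BJL}, the removal lemma gives more than is needed. It produces a few \emph{edges} which hit all the copies of $K_r$, whereas a few $j$-\emph{cliques} would be enough. Our main result is that for this weaker conclusion the tower disappears once $j\ge r/2+1$. We state it for an arbitrary graph $H$.

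\begin{theorem}\label{thm:removal}
Let $H$ be a graph with $h$ vertices and maximum degree $\Delta\ge1$, and let $j$ be an integer with $(\Delta+3)/2\le j\le h$. There is $C=C(H)$ such that the following holds for every $0<\eps\le1/2$ and
$$
\delta\ce\exp\left(-\eps^{-C\log(1/\eps)}\right).
$$
If an $n$-vertex graph $G$ has at most $\delta n^h$ copies of $H$, then there is a family of at most $\eps n^j$ subsets of $V(G)$, each of size $j$, such that the vertex set of every copy of $H$ contains one of them.
\end{theorem}

For example, if $G$ has at most $\delta n^4$ copies of $K_4$, then $\eps n^3$ triangles hit all of them. By the lower bound in~\eqref{eq:known}, $\delta$ cannot be polynomial in $\eps$ when $H=K_r$ and $j<r$. Theorem~\ref{thm:removal} improves the upper bound in~\eqref{eq:known} as follows.

\begin{theorem}\label{thm:RS}
For all integers $r>j\ge r/2+1$, we have
$$
f_{j,r}(n)\le n^j\exp\bigl(-\Omega(\sqrt{\log\log n})\bigr).
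$$
\end{theorem}

The value $j=r-1$ is allowed for every $r\ge4$, and this gives a quantitative form of the theorem of~\cite{BJL} with no restriction on the part sizes.

\begin{corollary}\label{cor:multipartite}
For every $r\ge4$ and all positive integers $s_1\le\dots\le s_r$, we have
$$
\ex(n,K_r,K_{s_1,\ldots,s_r})\le n^{r-1/(s_1\cdots s_{r-1})}\exp\bigl(-\Omega(\sqrt{\log\log n})\bigr).
$$
\end{corollary}

\noindent
In particular, for fixed $r\ge4$ and $t\ge2$,
$$
n^{r-1}\exp\bigl(-O(\sqrt{\log n})\bigr)\le\ex(n,K_r,K_{1,\ldots,1,t})\le n^{r-1}\exp\bigl(-\Omega(\sqrt{\log\log n})\bigr).
$$

Our last application is to a question of Gerbner, M\'esz\'aros, Methuku and Palmer~\cite{GMMP}. Let $\ex(n,K_r,\text{rainbow-}K_r)$ be the largest number of copies of $K_r$ in a properly edge-colored $n$-vertex graph in which every $K_r$ has two edges of the same color. This is only of interest for $r\ge4$. Gowers and Janzer~\cite{GJ} showed that it is then $n^{r-1-o(1)}$, and the removal lemma shows that it is $o(n^{r-1})$.

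\begin{corollary}\label{cor:rainbow}
For every $r\ge4$, we have
$$
\ex(n,K_r,\textup{rainbow-}K_r)\le n^{r-1}\exp\bigl(-\Omega(\sqrt{\log\log n})\bigr).
$$
\end{corollary}

Theorem~\ref{thm:removal} requires $j\ge3$ unless $\Delta=1$. It therefore does not improve the ordinary removal lemma, and it says nothing new about triangles. In particular, we do not answer the question from~\cite{BJL} of whether $\ex(n,K_3,K_{1,2,2})\ge n^{5/2-o(1)}$.

\section{Proofs}\label{sec:proofs}

We follow the entropy increment proof of the removal lemma due to Fox~\cite{Fox}, in the form which uses the weak regularity lemma of Frieze and Kannan~\cite{FK}; see~\cite{CF}. That proof refines a vertex partition $O(\log(1/\eps))$ times. If the current partition has $m$ parts, then each pair of parts is regularized separately, so the next partition has exponentially many parts in $m$. This is the source of the tower. We show that, under the assumption on $j$, all pairs can be regularized together with only \emph{polynomially} many parts in $m$.

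The reason is a covering estimate for bilinear forms (Lemma~\ref{lem:cover}). Estimates of this kind are known: they underlie the exponential lower bound of Kerenidis and de Wolf~\cite{KdW} for two-query locally decodable codes, and they appear as bounds on Gaussian width in~\cite{BDG,BG}. What is new here is their use in a regularity argument (Lemmas~\ref{lem:dual} and~\ref{lem:regularity}).

All logarithms are natural. Finite sets carry the uniform probability measure, and $\E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to this measure when applied to functions on them. We write $\|\cdot\|_{\op}$ and $\|\cdot\|_{\HS}$ for the operator norm and the Hilbert--Schmidt norm.

\subsection{A covering lemma}

We need two standard facts. The first is Sudakov's minoration, see~\cite[Theorem~3.18]{LT}.

\begin{lemma}\label{lem:sudakov}
There is an absolute constant $C_0$ with the following property. If $(Z_s)_{s\in S}$ is a finite family of centered, jointly Gaussian random variables with $\E(Z_s-Z_t)^2\ge\theta^2$ for all $s\ne t$, then $\theta\sqrt{\log|S|}\le C_0\,\E\max_{s\in S}Z_s$.
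\end{lemma}

The second is the noncommutative Khintchine inequality of Lust-Piquard~\cite{LP}, in the form given in~\cite[Theorem~3.2]{vH}.

\begin{lemma}\label{lem:khintchine}
Let $A_1,\ldots,A_\ell$ be real symmetric matrices of the same order, and let $g_1,\ldots,g_\ell$ be independent standard Gaussian random variables. For every positive integer $p$,
$$
\E\tr\Bigl[\Bigl(\sum_ig_iA_i\Bigr)^{2p}\Bigr]\le(2p-1)^p\,\tr\Bigl[\Bigl(\sum_iA_i^2\Bigr)^p\Bigr].
$$
\end{lemma}

\begin{lemma}\label{lem:cover}
Let $Y$ be a nonempty finite set, let $N\ge2$ and let $0<\theta\le1$. Let $\cH,\cH'$ be finite-dimensional real Hilbert spaces, and for each $y\in Y$ let $T_y\colon\cH'\to\cH$ be a linear map with $\|T_y\|_{\op}\le1$ and $\|T_y\|_{\HS}^2\le N$. Then the set of functions
$$
\bigl\{\,y\mapsto\langle u,T_yv\rangle\ :\ u\in\cH,\ v\in\cH',\ \|u\|\le1,\ \|v\|\le1\,\bigr\}
$$
can be covered by $\exp(O(\theta^{-2}\log N))$ balls of radius $\theta$ in $L^2(Y)$, where the implied constant is absolute.
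\end{lemma}

\begin{proof}
Choose orthonormal bases, and consider the symmetric matrices
$$
A_y\ce\frac{1}{\sqrt{|Y|}}\begin{pmatrix}0&T_y\\T_y^{\mathsf T}&0\end{pmatrix}.
$$
The matrix $B\ce\sum_yA_y^2$ is positive semidefinite, with $\|B\|_{\op}\le1$ and $\tr B\le2N$. Hence $\tr B^p\le2N$ for every integer $p\ge1$. Let $(g_y)_{y\in Y}$ be independent standard Gaussian random variables, and put $A\ce\sum_yg_yA_y$. By Jensen's inequality and Lemma~\ref{lem:khintchine} with $p=\lceil\log(2N)\rceil$,
$$
\E\|A\|_{\op}\le\bigl(\E\tr A^{2p}\bigr)^{1/(2p)}\le\sqrt{2p}\,(2N)^{1/(2p)}=O\bigl(\sqrt{\log N}\bigr).
$$

Let $S$ be a finite set of functions of the given form whose pairwise distances in $L^2(Y)$ are at least $\theta$. For $\varphi\in S$, let $Z_\varphi\ce|Y|^{-1/2}\sum_yg_y\varphi(y)$. Then $Z_\varphi\le\|A\|_{\op}$ and $\E(Z_\varphi-Z_\psi)^2=\|\varphi-\psi\|_2^2$. Lemma~\ref{lem:sudakov} gives $\log|S|=O(\theta^{-2}\log N)$. The balls of radius $\theta$ around a maximal such $S$ form the required cover.
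\end{proof}

\subsection{Weak regularity with polynomially many parts}

In this subsection and the next, we fix $H$ and $j$ as in Theorem~\ref{thm:removal}. Let $V(H)=[h]$ and $k\ce|E(H)|$, and note that $j\ge2$. Implied constants depend only on $H$.

Let $V$ be a finite set. For $\lambda\colon V^h\to[0,\infty)$ and $I\subseteq[h]$, the \emph{marginal} $\lambda_I\colon V^I\to[0,\infty)$ is obtained by averaging $\lambda$ over the coordinates outside $I$. For $M\ge2$, we call $\lambda$ an \emph{$M$-bounded density} if $\E\lambda=1$ and
$$
\lambda_I\le M\quad\text{everywhere, for every }I\subseteq[h]\text{ with }|I|\le j.
$$
It is enough to check this when $|I|=j$. A function indexed by an edge $ab$ of $H$ is always a function of the two coordinates $x_a,x_b$.

For a partition $\cP$ of $V$, a \emph{$\cP$-box} in $V^\ell$ is a product of $\ell$ parts of $\cP$. For a function $F$ on $V^\ell$, let $F^{\cP}$ be obtained by replacing $F$ on every $\cP$-box by its average. The map $F\mapsto F^{\cP}$ is an orthogonal projection, and it commutes with taking marginals. In particular, if $\mu$ is an $M$-bounded density, then so is $\mu^{\cP}$.

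The next lemma is the only place where we use that $j\ge(\Delta+3)/2$ in full.

\begin{lemma}\label{lem:dual}
Let $\cP$ be a partition of $V$ into at most $m$ parts, where $m\ge2$, and let $\lambda$ be an $M$-bounded density which is constant on $\cP$-boxes. Fix $ab\in E(H)$, and for every other edge $cd$ of $H$ let $\varphi_{cd}\colon V^2\to[0,1]$ be arbitrary. Define
\begin{equation}\label{eq:dual}
\Phi(x_a,x_b)\ce\E_{(x_c)_{c\ne a,b}}\Bigl[\lambda(x)\prod_{cd\in E(H)\setminus\{ab\}}\varphi_{cd}(x_c,x_d)\Bigr].
\end{equation}
Then for every $0<\theta\le1$ there is a partition $\cR$ of $V$ such that
$$
\|\Phi-\Phi^{\cR}\|_2\le\theta\qquad\text{and}\qquad\log|\cR|=O\bigl((M/\theta)^2\log m\bigr).
$$
\end{lemma}

\begin{proof}
The vertex $a$ has at most $\Delta-1\le2(j-2)$ neighbors other than $b$. Split them into two disjoint sets $I$ and $J$, possibly empty, with $|I|,|J|\le j-2$.

Fix a part $X\in\cP$. As long as $x_a\in X$, the value $\lambda(x)$ does not depend on $x_a$. For $y\in V$, take any $x_a\in X$, put $x_b=y$, and define
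$$
L_y(x_I,x_J)\ce\E\bigl[\lambda(x)\bigr],\qquad
T_y(x_I,x_J)\ce\E\Bigl[\lambda(x)\prod_{cd\in E(H):\ a\notin\{c,d\}}\varphi_{cd}(x_c,x_d)\Bigr],
$$
where both averages are over the coordinates outside $\{a,b\}\cup I\cup J$. Neither function depends on the choice of $x_a\in X$, and $0\le T_y\le L_y$. We regard $T_y$ as the operator from $L^2(V^J)$ to $L^2(V^I)$ given by $(T_yv)(x_I)=\E_{x_J}[T_y(x_I,x_J)v(x_J)]$, and likewise for $L_y$. For $z\in X$, let
$$
u_z(x_I)\ce\prod_{c\in I}\varphi_{ac}(z,x_c),\qquad v_z(x_J)\ce\prod_{c\in J}\varphi_{ac}(z,x_c).
$$
Then $\|u_z\|_2\le1$, $\|v_z\|_2\le1$, and
\begin{equation}\label{eq:bilinear}
\Phi(z,y)=\langle u_z,T_yv_z\rangle\qquad\text{for all }z\in X,\ y\in V.
\end{equation}

We now bound the norms of $T_y$. The average of $L_y$ over $x_J$ is a value of the marginal $\lambda_{\{a,b\}\cup I}$, and its average over $x_I$ is a value of $\lambda_{\{a,b\}\cup J}$. Both marginals involve at most $j$ coordinates, so they are at most $M$. By the Cauchy--Schwarz inequality, all $u\in L^2(V^I)$ and $v\in L^2(V^J)$ satisfy
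$$
\E\bigl[L_y\,|u|\,|v|\bigr]\le\bigl(\E[L_yu^2]\bigr)^{1/2}\bigl(\E[L_yv^2]\bigr)^{1/2}\le M\|u\|_2\|v\|_2 .
$$
Thus $\|L_y\|_{\op}\le M$ and $\|T_y\|_{\op}\le M$. Moreover, $L_y(x_I,x_J)$ depends on $x_I$ only through the $\cP$-box containing it, so $L_y$ has rank at most $m^{|I|}\le m^h$. Therefore
$$
\|T_y\|_{\HS}^2=\E[T_y^2]\le\E[L_y^2]=\|L_y\|_{\HS}^2\le m^hM^2 .
$$

Apply Lemma~\ref{lem:cover} to the operators $T_y/M$, with $N=m^h$ and radius $\theta/(2M)$. By~\eqref{eq:bilinear}, we can split $X$ into $\exp(O((M/\theta)^2\log m))$ classes so that, within each class, the functions $\Phi(z,\cdot)$ lie in one ball of radius $\theta/2$ in $L^2(V)$. Doing this for every $X\in\cP$ gives a partition $\cR_a$ of $V$. Exchanging the roles of $a$ and $b$ gives a partition $\cR_b$. Their common refinement $\cR$ satisfies the required bound on $\log|\cR|$.

Let $S_a$ and $S_b$ be the orthogonal projections which average over $x_a$ and over $x_b$, respectively, within the parts of $\cR$. Replacing each $\Phi(z,\cdot)$ by the center of its ball gives a function in the range of $S_a$ at distance at most $\theta/2$ from $\Phi$. Hence $\|\Phi-S_a\Phi\|_2\le\theta/2$, and similarly $\|\Phi-S_b\Phi\|_2\le\theta/2$. Since $\Phi^{\cR}=S_aS_b\Phi$, we get
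\[
\|\Phi-\Phi^{\cR}\|_2\le\|\Phi-S_a\Phi\|_2+\|S_a(\Phi-S_b\Phi)\|_2\le\theta.\qedhere
\]
\end{proof}

The usual energy increment now gives a counting lemma relative to $\lambda$.

\begin{lemma}\label{lem:regularity}
Let $\cP$, $m$ and $\lambda$ be as in Lemma~\ref{lem:dual}, let $f_{ab}\colon V^2\to[0,1]$ for $ab\in E(H)$, and let $0<\alpha\le1$. There is a refinement $\cQ$ of $\cP$ with $\log|\cQ|=O((M/\alpha)^4\log m)$ such that
\begin{equation}\label{eq:counting}
\Bigl|\,\E\Bigl[\lambda\prod_{ab\in E(H)}f_{ab}\Bigr]-\E\Bigl[\lambda\prod_{ab\in E(H)}f_{ab}^{\cQ}\Bigr]\Bigr|\le\alpha .
\end{equation}
\end{lemma}

\begin{proof}
The energy $q(\cQ)\ce\sum_{ab\in E(H)}\|f_{ab}^{\cQ}\|_2^2$ lies in $[0,k]$ and does not decrease under refinement. Start with $\cQ=\cP$, and suppose that~\eqref{eq:counting} fails for the current $\cQ$. Replacing the factors one at a time, we find an edge $ab$ with
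$$
\bigl|\langle f_{ab}-f_{ab}^{\cQ},\Phi\rangle\bigr|>\alpha/k,
$$
where $\Phi$ is given by~\eqref{eq:dual} for some choice of $\varphi_{cd}\in\{f_{cd},f_{cd}^{\cQ}\}$. Note that $0\le\Phi\le\lambda_{\{a,b\}}\le M$.

Apply Lemma~\ref{lem:dual} with $\theta=\alpha/(2k)$ and with the \emph{original} partition $\cP$. This is allowed because $\lambda$ has not changed and the functions $\varphi_{cd}$ in that lemma are arbitrary. Let $\cQ'$ be the common refinement of $\cQ$ and the resulting partition $\cR$. Then $\|\Phi-\Phi^{\cQ'}\|_2\le\alpha/(2k)$. Since $\|f_{ab}-f_{ab}^{\cQ}\|_2\le1$, it follows that
$$
\frac{\alpha}{2k}\le\bigl|\langle f_{ab}-f_{ab}^{\cQ},\Phi^{\cQ'}\rangle\bigr|
=\bigl|\langle f_{ab}^{\cQ'}-f_{ab}^{\cQ},\Phi\rangle\bigr|
\le M\,\|f_{ab}^{\cQ'}-f_{ab}^{\cQ}\|_2 .
$$
By Pythagoras' theorem, $q(\cQ')\ge q(\cQ)+\alpha^2/(2kM)^2$. We replace $\cQ$ by $\cQ'$ and repeat. The process stops after $O((M/\alpha)^2)$ steps, and each step adds $O((M/\alpha)^2\log m)$ to $\log|\cQ|$.
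\end{proof}

\subsection{The removal lemma}

We deduce Theorem~\ref{thm:removal} from the following statement about densities.

\begin{proposition}\label{prop:density}
Let $\mu\colon V^h\to[0,\infty)$ be an $M$-bounded density. For $ab\in E(H)$, let $w_{ab}\ce\mu_{\{a,b\}}$, and let $W\ce\prod_{ab\in E(H)}w_{ab}$. Then
$$
\E W\ge\exp\bigl(-M^{O(\log M)}\bigr).
$$
\end{proposition}

\begin{proof}
Put
$$
\eta\ce\frac{1}{8(8k)^{k}}\qquad\text{and}\qquad\sigma\ce\frac{\eta}{hM^{k+1}}.
$$
For a partition $\cP$ of $V$, define
$$
\Ent(\cP)\ce\sum_{ab\in E(H)}\E\bigl[w_{ab}^{\cP}\log w_{ab}^{\cP}\bigr],
$$
where $0\log0=0$. Each $w_{ab}^{\cP}$ has mean $1$ and is at most $M$, so $0\le\Ent(\cP)\le k\log M$.

\begin{claim}\label{cl:increment}
There is $C_1=C_1(H)$ with the following property. If $|\cP|\le m$, where $m\ge2$, and $\E W\le\eta(\sigma/m)^h$, then $\cP$ has a refinement $\cQ$ with
$$
\log|\cQ|\le M^{C_1}\log m\qquad\text{and}\qquad\Ent(\cQ)\ge\Ent(\cP)+\frac{1}{32k}.
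$$
\end{claim}

\begin{proof}
Let $\lambda\ce\mu^{\cP}$. This is an $M$-bounded density with $\lambda_{\{a,b\}}=w_{ab}^{\cP}$. We write $\Pr_\lambda$ for the probability measure on $V^h$ with density $\lambda$.

Call a part of $\cP$ \emph{small} if it has fewer than $\sigma|V|/m$ elements. The small parts have total measure at most $\sigma$, so the $\Pr_\lambda$-probability that some coordinate lies in a small part is at most $hM\sigma$. On a $\cP$-box with no small side, we have $\lambda\le(m/\sigma)^h$, because $\lambda$ is constant there and $\E\lambda=1$. As $W\le M^k$, we obtain
$$
\E[\lambda W]\le hM^{k+1}\sigma+(m/\sigma)^h\,\E W\le2\eta .
$$
Apply Lemma~\ref{lem:regularity} with $f_{ab}=w_{ab}/M$ and $\alpha=\eta/M^k$. Since $M\ge2$, this gives a refinement $\cQ$ of $\cP$ with $\log|\cQ|\le M^{C_1}\log m$ for a suitable $C_1$, and
\begin{equation}\label{eq:few}
\E\Bigl[\lambda\prod_{ab\in E(H)}w_{ab}^{\cQ}\Bigr]\le3\eta .
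\end{equation}

Let $\rho_{ab}\ce w_{ab}^{\cQ}/w_{ab}^{\cP}$ where $w_{ab}^{\cP}>0$, and $\rho_{ab}\ce1$ elsewhere. Then $w_{ab}^{\cQ}=\rho_{ab}w_{ab}^{\cP}$ everywhere. For every edge $ab$,
$$
\Pr\nolimits_\lambda\Bigl[w_{ab}^{\cP}<\frac{1}{4k}\Bigr]=\E\Bigl[w_{ab}^{\cP}\,\mathbf 1_{\{w_{ab}^{\cP}<1/(4k)\}}\Bigr]\le\frac{1}{4k}.
$$
Suppose that also $\Pr_\lambda[\rho_{ab}<1/2]\le1/(4k)$ for every edge $ab$. Then, with $\Pr_\lambda$-probability at least $1/2$, all $k$ factors $w_{ab}^{\cQ}$ are at least $1/(8k)$. The left side of~\eqref{eq:few} is then at least $\frac12(8k)^{-k}=4\eta$, a contradiction. Hence some edge $ab$ satisfies
\begin{equation}\label{eq:shatter}
\Pr\nolimits_\lambda\bigl[\rho_{ab}<1/2\bigr]>\frac{1}{4k}.
\end{equation}

Let $\psi(t)\ce t\log t-t+1$. This function is nonnegative on $[0,\infty)$, and $\psi(t)\ge\psi(1/2)>1/8$ for $t\le1/2$. For every edge $ab$, we have $\E[w_{ab}^{\cP}\log w_{ab}^{\cP}]=\E[w_{ab}^{\cQ}\log w_{ab}^{\cP}]$ and $\E w_{ab}^{\cQ}=\E w_{ab}^{\cP}$. Therefore
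$$
\E\bigl[w_{ab}^{\cQ}\log w_{ab}^{\cQ}\bigr]-\E\bigl[w_{ab}^{\cP}\log w_{ab}^{\cP}\bigr]
=\E\bigl[w_{ab}^{\cP}\,\psi(\rho_{ab})\bigr]\ge\frac18\Pr\nolimits_\lambda\bigl[\rho_{ab}<1/2\bigr].
$$
Summing over the edges and using~\eqref{eq:shatter} proves the claim.
\end{proof}

Let $\cP_0=\{V\}$ and $m_0=2$, and define $m_i$ by $\log m_{i+1}=M^{C_1}\log m_i$. As long as $\E W\le\eta(\sigma/m_i)^h$, Claim~\ref{cl:increment} turns a partition $\cP_i$ with at most $m_i$ parts into a partition $\cP_{i+1}$ with at most $m_{i+1}$ parts, and increases $\Ent$ by at least $1/(32k)$. This can happen at most $32k^2\log M$ times. Hence
$$
\E W>\eta(\sigma/m_i)^h\qquad\text{for some }i\le32k^2\log M.
$$
Since $\log m_i\le M^{C_1i}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Let $\cF$ be a maximal family of copies of $H$ in $G$, any two of which share fewer than $j$ vertices. Every copy of $H$ shares at least $j$ vertices with some member of $\cF$. So if $|\cF|\le2^{-h}\eps n^j$, then the $j$-subsets of the vertex sets of the members of $\cF$ form the required family. We assume that $|\cF|>2^{-h}\eps n^j$ and show that $G$ has more than $\delta n^h$ copies of $H$.

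Let $V=V(G)$ and $M=2^h/\eps$. For each member of $\cF$, fix an embedding of $H$ onto it, regarded as a point of $V^h$. Let $\mu$ equal $n^h/|\cF|$ at these points and $0$ elsewhere. Any $j$ coordinates determine at most one of the points, so every marginal of $\mu$ on $j$ coordinates is at most $n^j/|\cF|\le M$. Thus $\mu$ is an $M$-bounded density.

If $ab\in E(H)$ and $w_{ab}(x_a,x_b)>0$, then $x_ax_b\in E(G)$. So $W$ is supported on homomorphisms from $H$ to $G$, and $W\le M^k$. By Proposition~\ref{prop:density}, there are at least $\delta_0n^h$ such homomorphisms, where
$$
\delta_0=M^{-k}\exp\bigl(-M^{O(\log M)}\bigr)\ge\exp\bigl(-\eps^{-O(\log(1/\eps))}\bigr).
$$
At most $\binom h2n^{h-1}$ of them are not injective. Hence, if $n\ge h^2/\delta_0$, then $G$ has at least $\delta_0n^h/(2\cdot h!)$ copies of $H$. If $n<h^2/\delta_0$, we use only that $G$ has at least one copy. In both cases $G$ has at least $(\delta_0/h^2)^hn^h$ copies of $H$, which is more than $\delta n^h$ if $C$ is large enough.
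\end{proof}

\subsection{Counting cliques}

In the three proofs below, $n$ is large and
$$
\eps\ce\exp\bigl(-c\sqrt{\log\log n}\bigr),
$$
where $c>0$ is chosen so that $Cc^2\le1/2$ for the relevant constant $C$ from Theorem~\ref{thm:removal}. The corresponding $\delta$ satisfies $\delta\ge\exp(-\sqrt{\log n})$. When $H$ is a clique, we may discard the sets given by Theorem~\ref{thm:removal} which are not cliques.

\begin{proof}[Proof of Theorem~\ref{thm:RS}]
Suppose that each $K_j$ in $G$ lies in at most one $K_r$. Then $G$ has at most $n^j\le\delta n^r$ copies of $K_r$. For $H=K_r$ we have $(\Delta+3)/2=r/2+1$, so Theorem~\ref{thm:removal} gives at most $\eps n^j$ copies of $K_j$ such that every $K_r$ contains one of them. Hence $G$ has at most $\eps n^j$ copies of $K_r$.
\end{proof}

The next deduction is a variant of the double counting in~\cite{BJL}.

\begin{proof}[Proof of Corollary~\ref{cor:multipartite}]
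Let $G$ be $K_{s_1,\ldots,s_r}$-free with $N$ copies of $K_r$. Put $S\ce s_1\cdots s_{r-1}$ and $s\ce s_{r-1}$. By~\eqref{eq:erdos}, we have $N\le\delta n^r$. Since $r-1\ge r/2+1$, Theorem~\ref{thm:removal} gives a family $\cS$ of at most $\eps n^{r-1}$ copies of $K_{r-1}$ such that every $K_r$ contains one of them. For $F\in\cS$, let $d(F)$ be the number of common neighbors of its vertices, so that $N\le\sum_{F\in\cS}d(F)$.

If $s=1$, then $S=1$ and $d(F)<s_r$ for every $F$. Thus $N\le s_r\eps n^{r-1}$, as required.

Now let $s\ge2$. The common neighborhood of any $s$ vertices is $K_{s_1,\ldots,s_{r-2},s_r}$-free, so by~\eqref{eq:erdos} it contains $O(n^{r-1-s/S})$ copies of $K_{r-1}$. Therefore
$$
\sum_{F\in\cS}d(F)^s=O\Bigl(|\cS|+\sum_{F\in\cS}\binom{d(F)}{s}\Bigr)=O\bigl(n^{s+r-1-s/S}\bigr).
$$
By H\"older's inequality,
\[
N\le|\cS|^{1-1/s}\Bigl(\sum_{F\in\cS}d(F)^s\Bigr)^{1/s}=O\bigl(\eps^{1-1/s}n^{r-1/S}\bigr)=O\bigl(\sqrt{\eps}\,n^{r-1/S}\bigr).\qedhere
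\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rainbow}]
Let $G$ be properly edge-colored with $N$ copies of $K_r$, each having two edges of the same color. Call a $K_4$ \emph{bad} if it has two edges of the same color. Such edges are disjoint, so every triangle lies in at most three bad copies of $K_4$: once we choose the edge of the triangle whose color is repeated, the fourth vertex is determined. Every $K_r$ consists of a clique $U$ on $r-4$ vertices and a bad $K_4$ in the common neighborhood of $U$. In particular, $N\le3n^{r-1}$.

Suppose that the common neighborhood of $U$ has at most $\delta n^4$ copies of $K_4$. Add isolated vertices so that it has $n$ vertices, and apply Theorem~\ref{thm:removal} with $H=K_4$ and $j=3$. We see that at most $3\eps n^3$ of these copies are bad. The number of remaining cliques $U$ is at most $\binom r4N/(\delta n^4)=O(n^{r-5}/\delta)$, and each of them contributes at most $3n^3$ bad copies. Hence
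\[
N\le3\eps n^{r-1}+O(n^{r-2}/\delta)=O(\eps n^{r-1}).\qedhere
\]
\end{proof}

\section{Concluding remarks}

Proposition~\ref{prop:density} does not refer to a host graph. Applying it with $H=K_h$, we see that Theorem~\ref{thm:removal} holds for $j\ge h/2+1$, with the same proof, for any pattern on $h$ vertices which is defined by conditions on pairs. This includes induced subgraphs, and subgraphs of directed, ordered or edge-colored graphs.

Our argument does not extend to $H=K_3$ and $j=2$, because Lemma~\ref{lem:dual} is false there. Let $\cP$ have $m$ equal parts indexed by $\mathbb Z_m$, and let $\lambda$ equal $m$ on the boxes whose indices sum to zero and $0$ elsewhere. All marginals of $\lambda$ on two coordinates are identically $1$. Take $\varphi_{23}\equiv1$. By a suitable choice of $\varphi_{13}$, each row $\Phi(x_1,\cdot)$ can be made into any $\{0,1\}$-valued function which is constant on the parts of $\cP$. Approximating such a $\Phi$ can require $2^{\Omega(m)}$ parts. So the Ruzsa--Szemer\'edi problem itself remains untouched. The same is true of $\ex(n,K_3,K_{1,2,2})$, which is known to lie between $\Omega(n^{2.0002})$, by a construction of Goenka~\cite{Goenka}, and $O(n^{5/2}/\sqrt{\log n})$, by~\cite{CG}.

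For $r\ge4$, a large gap remains between Theorem~\ref{thm:RS} and the lower bound in~\eqref{eq:known}. In our proof, the logarithm of the number of parts is multiplied by a power of $1/\eps$ in each of $O(\log(1/\eps))$ rounds, and we do not know whether any loss of this kind is necessary.

\begin{problem}
Is there a constant $c>0$ such that
$$
\ex(n,K_4,K_{1,1,1,2})\le n^3\exp\bigl(-(\log n)^c\bigr)
$$
for all sufficiently large $n$?
\end{problem}

\end{document}
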